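# Large Sample Risk of Convex Least Squares at Smooth Regression Functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** With $d\ge5$ covariates, convex least squares has worst-case squared error of order $n^{-2/d}$, up to logarithms, while the minimax rate is $n^{-4/(d+4)}$. The known slow examples are piecewise affine functions that change with $n$. We determine whether the estimator is also suboptimal at a fixed smooth function such as $\|x\|^2$. The answer is the same for every polytopal support and every $C^4$ regression function with positive definite Hessian. First, we prove a localization lemma that carries the exponential decay behind partitioning-based estimators over to the convexity constraint. Second, we show that the estimator has an upward bias of order $n^{-1/d}$ within distance $n^{-1/(2d)}$ of the boundary. Third, we bound its mean squared error below by $n^{-5/(2d)}$ and above by $n^{-5/(2d)}+n^{-4/(d+4)}$, up to constants. The minimax rate is therefore attained when $d=5,6$. It is missed by a power of $n$ for every $d\ge7$, where the exact order is $n^{-5/(2d)}$.

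## 1. Introduction

Let $(y_i,x_i)$, $i=1,\dots,n$, be independent and identically distributed, with
$$y_i=\mu(x_i)+\varepsilon_i,\qquad \mathbb E[\varepsilon_i\mid x_i]=0,\qquad \mathbb E[\varepsilon_i^2\mid x_i]=\sigma^2(x_i).\tag{1.1}$$
The covariates take values in a polytope $\mathcal X\subset\mathbb R^d$, and $\mu$ is convex. Given a class $\mathcal F$ of convex functions, the convex least squares estimator is
$$\widehat\mu\in\arg\min_{g\in\mathcal F}\sum_{i=1}^n(y_i-g(x_i))^2.\tag{1.2}$$
The usual choices of $\mathcal F$ are all convex functions, or those obeying a uniform bound, a Lipschitz bound, or both.

The minimax rate over the restricted classes is $n^{-4/(d+4)}$ in squared error. For $d\le4$, least squares attains it up to logarithms. Kur, Gao, Guntuboyina and Sen [14] proved that for $d\ge5$ its worst-case rate is only $n^{-2/d}$, again up to logarithms. Their lower bound uses a piecewise affine approximation of $\|x\|^2$ with about $\sqrt n$ pieces, so the regression function is tailored to the sample size.

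This leaves open whether the estimator loses anything at a fixed smooth function. To our knowledge, the available bounds at $\|x\|^2$ place the risk between about $n^{-4/d}$ and $n^{-2/d}$. The minimax rate lies strictly inside that range. We prove that, for $d\ge5$ and every smooth $\mu$ with positive definite Hessian,
$$n^{-5/(2d)}\ \lesssim\ \mathbb E\Big[\frac1n\sum_{i=1}^n(\widehat\mu(x_i)-\mu(x_i))^2\Big]\ \lesssim\ n^{-5/(2d)}+n^{-4/(d+4)}.\tag{1.3}$$
Since $5/(2d)<4/(d+4)$ exactly when $d\ge7$, suboptimality at smooth functions begins in dimension seven. From that dimension on, the two sides of (1.3) match. For $d=5,6$, the upper bound is the minimax rate, but we do not determine the exact order.

The method starts from an idea in Cattaneo, Farrell and Feng's analysis of partitioning-based series estimators [5]. They bound the data on each cell of a partition, and combine the cells using the exponential off-diagonal decay of the inverse Gram matrix. The estimator (1.2) has no Gram matrix. However, the decay can be traced to the fact that a local approximation space is nearly preserved under multiplication by a slowly varying weight. This property has a counterpart for convex functions.

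Section 3 develops that counterpart, which is the first contribution of the paper. It allows the estimation error to be removed from any collection of cells, without losing convexity, at a cost governed by the number of cells removed. The second contribution, in the same section, identifies a boundary bias that yields the lower bound in (1.3).

The third contribution is the upper bound, given in Section 4. Localization moves the problem to a torus. There, averaging over translations shows that a perturbation of size $n^{-2/(d+4)}$ fits the noise almost as well as a much larger one. Section 5 contains all proofs, and Section 6 closes the paper.

### 1.1 Related Literature

Consistency of multivariate convex least squares is proved in [18, 21]. Minimax rates and upper bounds appear in [2, 11], and a computationally efficient estimator attaining the minimax rate up to logarithms is given in [15]. The shape of the support matters: on a ball, bounded least squares attains the slower minimax rate $n^{-2/(d+1)}$ [13]. Boundary behavior for $d=1$ is studied in [10].

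That least squares can be suboptimal over large classes goes back to [3]. The closest work to ours is [14]. Kur and Rakhlin [17] bound the error at every function from below by the squared Gaussian complexity, which is of order $n^{-4/d}$ here. Kur, Putterman and Rakhlin [16] show that the variance of least squares is at most of minimax order, so that suboptimality comes from bias. The covering and concentration step in our Lemma 4.1 follows the spirit of that paper and of [6].

The decay estimate used in [5] is due to Demko [8], and deriving decay from slowly varying weights is classical [1]. Cutting and pasting competitors is a standard device in stochastic homogenization [7]. Local perturbations have also been used to obtain local and uniform rates for Lipschitz least squares [20, 22].

### 1.2 Notation

Throughout,
$$h=n^{-1/(2d)},\qquad\text{so that}\qquad h^4=n^{-2/d},\quad h^5=n^{-5/(2d)},\quad h^d=n^{-1/2}.$$
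We write $\mathbb E_n[g]=n^{-1}\sum_i g(x_i)$, $\|g\|_n^2=\mathbb E_n[g^2]$ and $\mathbb W(g)=n^{-1}\sum_i\varepsilon_ig(x_i)$. The symbol $\|\cdot\|$ is the Euclidean or operator norm, $|B|$ is volume, and $tB$ is the closed dilation of a parallelepiped $B$ about its center.

For continuous $g$, an inequality $\nabla^2g\succeq-A$ is meant in the sense of distributions. It is a local property, and $\nabla^2g\succeq0$ on an open convex set is equivalent to convexity.

Constants $c,C>0$, including those implicit in $\lesssim$ and $\asymp$, do not depend on $n$. All statements are for large $n$. An event has *overwhelming probability* if it fails with probability at most $C\exp(-n^c)$. We freely intersect polynomially many such events.

## 2. Setup

The first assumption describes the model.

**Assumption 1 (Data Generating Process).** The data obey (1.1), $d\ge5$, and $\mathcal X$ is a compact convex polytope with nonempty interior.

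**(a)** The density $f$ of $x_i$ and the function $\sigma$ are restrictions to $\mathcal X$ of positive $C^3$ functions defined near $\mathcal X$.

**(b)** $\varepsilon_i=\sigma(x_i)e_i$, where $e_i$ is sub-Gaussian, has mean zero and variance one, and is independent of $x_i$.

**(c)** $\mu$ is $C^4$ near $\mathcal X$, and $\nabla^2\mu$ is positive definite on $\mathcal X$.

Parts (a) and (b) include the uniform design and Gaussian errors of [14]. The next assumption says that any restriction other than convexity is slack at $\mu$.

**Assumption 2 (Function Class).** $\mathcal F$ is a convex set of real-valued convex functions on $\mathcal X$, and $\widehat\mu$ is a measurable solution of (1.2). For some $\delta>0$, the class contains every convex $g$ with $\|g-\mu\|_\infty+\mathrm{Lip}(g-\mu)\le\delta$.

This covers the unrestricted estimator. It also covers the bounded and Lipschitz estimators whenever $\mu$ satisfies the imposed bounds strictly.

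After a translation and a dilation, we may suppose that $\mathcal X\subset[1/4,3/4]^d$. We regard $\mathcal X$ as a subset of the torus $\mathbb T=(\mathbb R/\mathbb Z)^d$. Using a smooth cutoff, extend $f$ and $\sigma$ to positive $C^3$ functions on $\mathbb T$. Likewise, extend $\nabla^2\mu$ to a $C^2$ field $H$ of symmetric matrices with $\lambda I\preceq H\preceq\Lambda I$ for some $\lambda>0$. Outside $\mathcal X$, the field $H$ need not be a Hessian. For $0<a\le1$, define
$$\mathcal S(a)=\{v\in C(\mathbb T):\ \|v\|_\infty\le a,\ \ \nabla^2v\succeq-H\}.$$
By (5.1) below, its members are $C\sqrt a$-Lipschitz. Hence $\mathcal S(a)$ is compact in the uniform norm. For small $a$, we also have $\mu+v\in\mathcal F$ for every $v\in\mathcal S(a)$.

## 3. Localization and Boundary Bias

The following lemma, proved in §5.2, splits any possible estimation error into two parts. One part is uniformly small and vanishes near the boundary. The other contributes little to fitting the noise.

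**Lemma 3.1 (Localization).** *Suppose Assumption 1 holds. There is a constant $C_1\ge1$ such that the following holds with overwhelming probability. For every $u:\mathcal X\to\mathbb R$ with $\mu+u$ convex, there is a weight $w:\mathbb T\to(0,1]$ such that:*

*(i) $w=1$ within distance $h$ of $\partial\mathcal X$;*

*(ii) $(1-w)u$, extended by zero outside $\mathcal X$, belongs to $\mathcal S(C_1h^2)$;*

*(iii) $|\mathbb W(wu)|\le\frac14\mathbb E_n[wu^2]+C_1h^5$.*

The weight equals one on the cells that lie near the boundary or on which $u$ is large. It decays exponentially away from those cells. The term $h^5$ is the product of $h$, the volume of the boundary cells, and $h^4$, the amount of noise that can be fitted per unit volume.

Fix a facet of $\mathcal X$, and let $t_1(x)$ be the distance from $x$ to its hyperplane. Put $\mathcal L=\{x\in\mathcal X:t_1(x)<h\}$ and $q=(h-t_1)_+^2$.

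**Theorem 3.1 (Boundary Bias).** *Suppose Assumptions 1 and 2 hold. With overwhelming probability,*
$$\frac{\mathbb E_n[q(\widehat\mu-\mu)]}{\mathbb E_n[q]}\ge c\,n^{-1/d},\qquad c\,n^{-5/(2d)}\le\|(\widehat\mu-\mu)1_{\mathcal L}\|_n^2\le C\,n^{-5/(2d)}.$$

The proof, in §5.3, shows why the estimator bends upward at the boundary. Extra curvature in the normal direction leaves more room to fit individual observations. Multiplying that curvature by $M$ multiplies the attainable fit by about $M^{1/d}$. Next to a facet, curvature can be added without removing any elsewhere.

## 4. Mean Squared Error and Convergence Rates

### 4.1 Risk Bounds

The main result concerns the error at the design points.

**Theorem 4.1 (Mean Squared Error).** *Suppose Assumptions 1 and 2 hold. Then*
$$n^{-5/(2d)}\lesssim\mathbb E\|\widehat\mu-\mu\|_n^2\lesssim n^{-5/(2d)}+n^{-4/(d+4)}.$$
*In particular, the risk is $O(n^{-4/(d+4)})$ for $d=5,6$, and is of exact order $n^{-5/(2d)}$ for $d\ge7$.*

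The proof is in §5.5. For bounded classes, §5.6 transfers the result to the integrated mean squared error (IMSE).

**Theorem 4.2 (IMSE).** *Suppose Assumptions 1 and 2 hold and $\mathcal F$ is uniformly bounded. Then*
$$\mathbb E\int_{\mathcal X}(\widehat\mu-\mu)^2f\,dx\quad\begin{cases}\lesssim n^{-4/(d+4)},&d=5,6,\\[2pt] \asymp n^{-5/(2d)},&d\ge7.\end{cases}$$

### 4.2 Comparison with a Periodic Problem

The upper bound uses an auxiliary sample on the torus. Let $Z=\int_{\mathbb T}f$. Let $(x_j^*,e_j^*)$, $j\ge1$, be i.i.d., where $x_j^*$ has density $f/Z$ and $e_j^*$ is an independent copy of $e_1$. We may take the observed sample to consist of the first $n$ pairs with $x_j^*\in\mathcal X$. Define
$$\mathbb W^*(g)=\frac1n\sum_{j\le\lceil Zn\rceil}\sigma(x_j^*)e_j^*g(x_j^*),\qquad \mathscr D(a)=\max_{v\in\mathcal S(a)}\mathbb W^*(v).$$
The number of indices $j\le\lceil Zn\rceil$ with $x_j^*\in\mathcal X$ is binomial with mean $n+O(1)$. Summing the absolute errors of the unmatched observations gives a random variable $S$ such that
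$$|\mathbb W^*(g1_{\mathcal X})-\mathbb W(g)|\le S\|g\|_\infty\ \text{ for all }g,\qquad \mathbb ES\lesssim n^{-1/2}.\tag{4.1}$$

The argument then has two steps.

**Step 1.** Allowing larger amplitudes does little to improve the fit on the torus. This is the lemma below, proved in §5.4.

**Step 2.** The estimation error can be localized and pasted into a maximizer for $\mathscr D(n^{-2/(d+4)})$. By Step 1, it cannot fit the noise much better than that maximizer does. The least squares criterion then forces it to be small.

**Lemma 4.1 (Small Amplitudes Suffice).** *Suppose Assumption 1 holds. For $0<a_1\le a_0\le1$,*
$$\mathbb E[\mathscr D(a_0)-\mathscr D(a_1)]\le C\big(h^4\sqrt{a_0}+n^{-1/2}a_1^{1-d/4}\big).$$

**Remark 4.1 (A Heuristic for the Exponent).** This remark is not proved and is not used below. Affine scaling suggests that perturbations of a smooth convex $g$ can fit an amount of noise proportional to $h^4(\det\nabla^2g)^{1/d}$ per unit volume. Expanding this concave reward makes (1.2) resemble a thin-plate spline with smoothing parameter $h^4$. Cubic smoothing splines have a boundary bias whose integrated square is the $5/4$ power of the smoothing parameter [19], which here gives $h^5$. The analogy suggests that our lower bound is also the true order for $d=5,6$.

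## 5. Technical Lemmas and Proofs

### 5.1 Technical Lemmas

We use three standard facts.

**Gradients.** Suppose $\nabla^2g\succeq-\Lambda I$ and $|g|\le a$ on the ball of radius $t$ around $x$. Then $g+\frac\Lambda2\|\cdot-x\|^2$ is convex there, so $g$ is locally Lipschitz. If $g$ is differentiable at $x$, the supporting hyperplane inequality gives
$$\|\nabla g(x)\|\le 2a/t+\Lambda t/2.\tag{5.1}$$

**Entropy.** Bronshtein [4] showed that the convex functions on a fixed cube, with fixed uniform and Lipschitz bounds, have uniform-norm covering numbers satisfying $\log N(\epsilon)\le C\epsilon^{-d/2}$. Let $\mathcal G$ be any uniformly bounded class with this entropy bound. Conditionally on $m$ design points, Dudley's entropy integral, truncated at $\epsilon_0=m^{-2/d}$, gives
$$\mathbb E\sup_{g\in\mathcal G}\Big|\sum_{i\le m}\varepsilon_ig(x_i)\Big|\le C\Big(m\epsilon_0+\sqrt m\int_{\epsilon_0}^\infty\epsilon^{-d/4}d\epsilon\Big)\le Cm^{1-2/d}.\tag{5.2}$$

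**Concentration.** Let $Y=\sup_{g\in\mathcal G}\sum_{i\le m}\varepsilon_ig(x_i)$, where $\mathcal G$ is a separable class bounded by $a$. The Doob martingale differences of $Y$ are bounded by $Ca(1+|e_i|)$, so they are conditionally sub-Gaussian (compare [12]). Therefore
$$\mathbb E\exp\{t(Y-\mathbb EY)\}\le\exp(Cma^2t^2),\qquad t\in\mathbb R.\tag{5.3}$$
This holds both unconditionally and conditionally on the design.

**Lemma 5.1 (One Cell).** *Let $B$ be a nonrandom parallelepiped with $3B\subset\mathcal X$ and $n|B|\ge n^{1/20}$. Let $E\subset B$ be a nonrandom Borel set. With overwhelming probability, and with constants uniform in $B$ and $E$:*

*(a) $|\mathbb W(g1_E)|\le Ch^4|B|^{1-2/d}\sup_{\frac32B}|g|$ for all $g$ convex on $\frac32B$;*

*(b) $|B|\sup_{2B}g^2\le C\|g1_{3B}\|_n^2$ for all $g$ convex on $3B$.*

*Part (a) also holds for $\mathbb W^*$ and any cube $B\subset\mathbb T$ with side in $[h,1/10]$.*

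*Proof.* Put $N=n|B|$, and use affine coordinates in which $B=[-1,1]^d$. Split $3B$ into $12^d$ cubes of side $1/2$. By Chernoff's bound, with overwhelming probability each contains between $cN$ and $CN$ design points.

(a) A convex function bounded by one on $\frac32B$ is $4$-Lipschitz on $B$. Condition on the design and apply (5.2) and (5.3) to the at most $CN$ points in $E$. The supremum of $n|\mathbb W(g1_E)|$ over these functions is at most $CN^{1-2/d}$, except with probability $\exp(-cN^{1-4/d})$. The same argument applies to $\mathbb W^*$.

(b) In each small cube, choose the design point at which $|g|$ is least. Let $G$ be the largest of the chosen values of $|g|$. Then $|B|G^2\le C\|g1_{3B}\|_n^2$.

The convex hull of the points chosen in the corner cubes contains $\frac52B$, so $g\le G$ there. Let $z\in\frac12B$ be a chosen point. For $x\in2B$, the point $x'=(3z-x)/2$ lies in $\frac52B$, and $z=\frac13x+\frac23x'$. Hence $g(x)\ge3g(z)-2g(x')\ge-5G$. ∎

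For $r\in[h,1/10]$ with $1/r$ an integer, let $\Delta_r$ be the partition of $\mathbb T$ into cubes of side $r$. The constants in the next two lemmas do not depend on $r$. The first uses a geometric decomposition toward the faces, as in the entropy calculations of [9, 14].

**Lemma 5.2 (Polytopal Cells).** *With overwhelming probability, for every $Q\in\Delta_r$ and every $g$ convex on $P=Q\cap\mathcal X$,*
$$|\mathbb W(g1_P)|\le Ch^4r^{d/2-2}\|g1_P\|_n.$$

*Proof.* We may assume $|P|>0$. The closure of $P$ has a bounded number of facets, so it can be triangulated into a bounded number of simplices.

Consider one simplex, with barycentric coordinates $t_0,\dots,t_d$, and the region in which $t_0$ is the largest coordinate. In that region, $t_1+\dots+t_d\le d/(d+1)$. Let $\gamma=2d/(2d+1)$. Up to a null set, the region is covered by those boxes
$$\prod_{j=1}^d(\gamma^{k_j+1},\gamma^{k_j}],\qquad k_1,\dots,k_d\in\{0,1,\dots\},$$
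in the coordinates $(t_1,\dots,t_d)$ that meet it.

On the threefold dilation of such a box, these coordinates are positive and their sum is at most $\frac{2-\gamma}{\gamma}\cdot\frac d{d+1}=1$. The dilations thus lie in the simplex. They have bounded overlap, and their volumes decay geometrically in $k_1+\dots+k_d$.

Repeat this for every vertex and every simplex. Up to a null set, we obtain a partition of $P$ into sets $E_k\subset B_k$, where the $B_k$ are parallelepipeds, the sets $3B_k\subset\mathcal X$ lie in the closure of $P$ with bounded overlap, and
$$\sum_k|B_k|^p\le C_p\,r^{dp}\qquad\text{for every }p>0.\tag{5.4}$$

Put $N=nr^d\ge\sqrt n$, and call $B_k$ *large* if $n|B_k|\ge N^{1/10}$. There are at most $Cn$ large boxes. Lemma 5.1, the Cauchy–Schwarz inequality and (5.4) with $p=1-4/d$ give
$$\sum_{\text{large}}|\mathbb W(g1_{E_k})|\le Ch^4\sum_k|B_k|^{1/2-2/d}\|g1_{3B_k}\|_n\le Ch^4r^{d/2-2}\|g1_P\|_n.$$

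Let $E$ be the union of the remaining $E_k$. By (5.4) with $p=1/10$,
$$n|E|\le N^{9/100}\sum_k(n|B_k|)^{1/10}\le CN^{1/5}\le CN^{1-4/d}.$$
For small $c$, we have $\mathbb E\exp(c\sum_i\varepsilon_i^21_E(x_i))\le\exp(Cn|E|)$. Hence $\sum_i\varepsilon_i^21_E(x_i)\le CN^{1-4/d}$ with overwhelming probability. By Cauchy–Schwarz,
$$|\mathbb W(g1_E)|\le C(N^{1-4/d}/n)^{1/2}\|g1_P\|_n=Ch^4r^{d/2-2}\|g1_P\|_n.\qquad∎$$

The last lemma supplies the exponential decay. Given $C_0\ge1$, call a continuous function $g$ *tame on* $Q\in\Delta_r$ if $|g|\le C_0r^2$ and $\nabla^2g\succeq-H$ in the interior of $2Q$.

**Lemma 5.3 (Exponential Weights).** *Fix $C_0\ge1$. To every nonempty $\mathcal B\subset\Delta_r$ one can assign a smooth $w:\mathbb T\to(0,1]$ with the following properties.*

*(a) $w=1$ on $3Q$ for every $Q\in\mathcal B$, and $\int_{\mathbb T}w\le Cr^d\,\#\mathcal B$.*

*(b) If $g$ is tame on $Q\in\Delta_r$, then $\nabla^2((1-w)g)\succeq-H$ in a neighborhood of $Q$.*

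*(c) With overwhelming probability, simultaneously for all $\mathcal B$, all $Q\in\Delta_r$ and all $g$ tame on $Q$,*
$$|\mathbb W^*(wg1_{Q\setminus\mathcal X})|\le Ch^4\int_Qw,\qquad\text{and}\qquad|\mathbb W(wg1_Q)|\le Ch^4\int_Qw\ \text{ if }3Q\subset\mathcal X.$$

*Proof.* Let $k(y)=\exp(1-\sqrt{1+\|y\|^2})$, so that $\|\nabla k\|\le k$ and $\|\nabla^2k\|\le2k$. Let $\phi$ be smooth and nondecreasing, with $\phi(t)=t$ on $[0,1/4]$ and $\phi=1$ on $[1/2,\infty)$. Write $c_Q$ for the center of $Q$. For $0<\tau\le1/(2\sqrt d)$, set
$$s(x)=\sum_{Q\in\mathcal B}\sum_{m\in\mathbb Z^d}k\big(\tau(x-c_Q-m)/r\big),\qquad w=\phi(s).$$
Then $s\ge1/2$ on $3Q$ for $Q\in\mathcal B$, and $w\le4s$. This gives (a) once $\tau$ is fixed. Since $t\phi'(t)+t^2|\phi''(t)|\le C\phi(t)$,
$$r\|\nabla w\|+r^2\|\nabla^2w\|\le C\tau w,\tag{5.5}$$
with $C$ independent of $\tau$.

Let $g$ be tame on $Q$. By (5.1), $\|\nabla g\|\le Cr$ almost everywhere on $\frac74Q$. On the interior of that cube, $\nabla^2(wg)=w\nabla^2g+\mathsf R$, where
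$$\mathsf R=\nabla w\nabla g'+\nabla g\nabla w'+g\nabla^2w.$$
By (5.5), $\|\mathsf R\|\le C\tau w$. Fix $\tau$ so small that $\|\mathsf R\|\le\lambda w$. Then
$$\nabla^2((1-w)g)\succeq-(1-w)H-\lambda wI\succeq-H,$$
which is (b).

Similarly, $\nabla^2(wg)\succeq-2\Lambda\bar wI$, where $\bar w=\sup_{2Q}w$. On $\frac32Q$, the function $wg$ is therefore the difference of the convex functions $wg+\Lambda\bar w\|\cdot-c_Q\|^2$ and $\Lambda\bar w\|\cdot-c_Q\|^2$. Both are bounded by $C\bar wr^2$. Lemma 5.1(a) bounds the quantities in (c) by $Ch^4r^d\bar w$, on an event that does not depend on $\mathcal B$ or $g$. Finally, (5.5) gives $r^d\bar w\le C\int_Qw$. ∎

### 5.2 Proof of Lemma 3.1

Let $K\ge1$ be a constant to be chosen, and take $r\in[Kh,2Kh]$ with $1/r$ an integer. Until $K$ is chosen, constants do not depend on it. We work on the events of Lemma 5.1(b) for the cubes of $\Delta_r$ and of Lemmas 5.2 and 5.3. We also require $\mathbb E_n[1_{3Q}]\le Cr^d$ for all $Q\in\Delta_r$, which has overwhelming probability by Chernoff's bound.

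Call $Q$ a *boundary cell* if $3Q$ meets $\partial\mathcal X$. There are at most $Cr^{1-d}$ boundary cells, and they cover all points within distance $r$ of $\partial\mathcal X$. Every other cell meeting $\mathcal X$ has $3Q\subset\mathcal X$. Call such a cell *good* if $\|u1_{3Q}\|_n^2\le r^{d+4}$, and *bad* otherwise.

For $Q$ meeting $\mathcal X$, let $\mu_Q$ be $\mu$ minus its tangent plane at a point of $Q\cap\mathcal X$. Both $\mu_Q$ and $u+\mu_Q$ are convex, and $|\mu_Q|\le Cr^2$ on $3Q\cap\mathcal X$. Applying Lemma 5.1(b) to $u+\mu_Q$ shows that $u$ is tame on every good cell, with a fixed constant $C_0$.

Let $\mathcal B$ consist of the boundary cells and the bad cells, and let $w$ be its weight from Lemma 5.3. Property (i) is immediate. The function $(1-w)u$ vanishes near every cell of $\mathcal B$. Near every good cell, it is bounded by $C_0r^2$ and satisfies Lemma 5.3(b). Its extension by zero therefore lies in $\mathcal S(C_0r^2)$, which gives (ii).

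For (iii), first let $Q\in\mathcal B$ and $P=Q\cap\mathcal X$. Apply Lemma 5.2 to $u+\mu_Q$ and to $\mu_Q$. Since $h\le r$,
$$|\mathbb W(u1_P)|\le Ch^4r^{d/2-2}\big(\|u1_P\|_n+r^{2+d/2}\big)\le\tfrac18\|u1_P\|_n^2+Ch^4r^d.$$
By Lemma 5.3(a) and (c), the good cells together contribute at most $Ch^4r^d\#\mathcal B$ to $|\mathbb W(wu)|$. As $w=1$ on the cells of $\mathcal B$,
$$|\mathbb W(wu)|\le\tfrac18\mathbb E_n[wu^2]+Ch^4r^d\,\#\mathcal B.$$

Moreover, $w=1$ on $3Q$ for every bad cell, and these dilations have bounded overlap. Thus
$$r^d\,\#\mathcal B\le Cr+r^{-4}\sum_{Q\text{ bad}}\|u1_{3Q}\|_n^2\le Cr+Cr^{-4}\mathbb E_n[wu^2].$$
Combining the last two displays,
$$|\mathbb W(wu)|\le\big(\tfrac18+CK^{-4}\big)\mathbb E_n[wu^2]+CKh^5.$$
Choose $K$ with $CK^{-4}\le1/8$, and then choose $C_1$. ∎

### 5.3 Proof of Theorem 3.1

Let $u=\widehat\mu-\mu$, and let $w$ be given by Lemma 3.1. Because $\mathcal F$ is convex, the first-order condition for (1.2) reads
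$$\mathbb E_n[u(g-u)]\ge\mathbb W(g-u)\qquad\text{whenever }\mu+g\in\mathcal F.\tag{5.6}$$
Taking $g=(1-w)u$ gives $\mathbb E_n[wu^2]\le\mathbb W(wu)$. Since $w=1$ on $\mathcal L$, Lemma 3.1(iii) yields
$$\|u1_{\mathcal L}\|_n^2\le\mathbb E_n[wu^2]\le2C_1h^5.\tag{5.7}$$
This is the asserted upper bound.

For the lower bounds, complete $t_1$ to orthonormal affine coordinates $(t_1,\dots,t_d)$ in which $[0,b]^d\subset\mathcal X$ for some $b>0$. Let $M\ge1$ be a constant, and put $s=M^{1/(2d)}h^2$. A box with sides $s/\sqrt M,s,\dots,s$ has volume $1/n$. For large $n$, we can place at least $b^{d-1}nh/4$ disjoint boxes of this shape in $[0,h/2]\times[0,b]^{d-1}$.

Fix a nonzero smooth function $\varphi$ supported in $(0,1)^d$, with $|\varphi|\le1$ and $\|\nabla^2\varphi\|\le\min(\lambda,1)$. Let $\varphi_k$ be its rescaling to the $k$th box, and define
$$\xi=s^2\sum_k\operatorname{sign}(\mathbb W(\varphi_k))\,\varphi_k.$$
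Then $\nabla^2\xi\succeq-\min(\lambda,1)\operatorname{diag}(M,1,\dots,1)$. On $\mathcal L$, we have $\nabla^2q=\operatorname{diag}(2,0,\dots,0)$, so $\mu+Mq+\xi$ is convex there.

Restricting to the event that the $k$th box contains exactly one design point gives
$$\mathbb E|n\mathbb W(\varphi_k)|\ge n\,\mathbb E|\varepsilon_1\varphi_k(x_1)|\,(1-C/n)^{n-1}\ge c.$$
Hence $\sum_k|\mathbb W(\varphi_k)|$ has mean at least $ch$. It is the supremum of $\mathbb W$ over the signed sums of the $\varphi_k$, which are bounded by one. By (5.3), with overwhelming probability,
$$\mathbb W(\xi)\ge c_1M^{1/d}h^5,$$
where $c_1$ does not depend on $M$. Fix $M$ so that $c_1M^{1/d}\ge C_1+2$.

Now let $g=(1-w)u+Mq+\xi$. On $\{t_1<h\}$, the function $\mu+g$ equals $\mu+Mq+\xi$. On $\{t_1>h/2\}$, it is the sum of the convex functions $\mu+(1-w)u$ and $Mq$. These regions overlap, so $\mu+g$ is convex on $\mathcal X$. Also $\|g\|_\infty+\mathrm{Lip}(g)=O(h)$, so $\mu+g\in\mathcal F$.

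By (5.6) and Lemma 3.1(iii),
$$\begin{aligned}M\,\mathbb E_n[uq]&\ge\mathbb W(\xi)+\big(\mathbb E_n[wu^2]-\mathbb W(wu)\big)+M\,\mathbb W(q)-\mathbb E_n[u\xi]\\&\ge2h^5+M\,\mathbb W(q)-\mathbb E_n[u\xi].\end{aligned}$$
By (5.7), $|\mathbb E_n[u\xi]|\le s^2\|u1_{\mathcal L}\|_n=O(h^{13/2})$. By (5.3), $\mathbb W(q)$ is sub-Gaussian with scale $Ch^{2+d}\le Ch^7$. Thus $|\mathbb W(q)|\le h^6$ with overwhelming probability. It follows that $\mathbb E_n[uq]\ge h^5/M$.

Finally, $\mathbb E_n[1_{\mathcal L}]\le Ch$ with overwhelming probability. Hence $\mathbb E_n[q]\le Ch^3$, which gives the bias bound. Also $\|q\|_n^2\le Ch^5$, and Cauchy–Schwarz gives
$$\|u1_{\mathcal L}\|_n^2\ge\frac{(\mathbb E_n[uq])^2}{\|q\|_n^2}\ge ch^5.\qquad∎$$

### 5.4 Proof of Lemma 4.1

**Uniform design and constant variance.** Suppose first that $x_j^*$ is uniform on $\mathbb T$ and $\sigma=1$. Let $A$ be any $C^2$ positive definite matrix field. Define $\mathcal S_A(a)$ and $\mathscr D_A(a)$ with $A$ in place of $H$, and put $D_A(a)=\mathbb E\mathscr D_A(a)$. We let $a$ range over a fixed bounded interval.

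By (5.1), adding a fixed quadratic turns the members of $\mathcal S_A(a)$ into uniformly bounded and uniformly Lipschitz convex functions on $[0,1]^d$. Bronshtein's bound therefore applies, and (5.2) gives
$$0\le D_A(a)\le Ch^4.\tag{5.8}$$

Take an $a$-net $\mathcal N\subset\mathcal S_A(2a)$ in the uniform norm, with $\log\#\mathcal N\le Ca^{-d/2}$. For $\zeta\in\mathcal N$ and $z\in\mathbb R^d$, let
$$F_\zeta(z)=\sup\big\{\mathbb W^*(v(\cdot+z)):\ v\in\mathcal S_A(2a),\ \|v-\zeta\|_\infty\le a\big\}.$$
Then $\mathscr D_A(2a)=\max_\zeta F_\zeta(0)$. By (5.3) and the bound for a finite maximum of sub-Gaussian variables,
$$D_A(2a)\le\max_{\zeta\in\mathcal N}\mathbb EF_\zeta(0)+Cn^{-1/2}a^{1-d/4}.\tag{5.9}$$

Fix $\zeta$. The design is translation invariant, so $\mathbb EF_\zeta(z)$ does not depend on $z$. Let $\psi$ be a smooth, even, compactly supported probability density. Put $R=a^{1/4}$ and $\psi_R=R^{-d}\psi(\cdot/R)$.

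Fix the data and $\epsilon>0$. For each $z$, choose $v_z$ attaining $F_\zeta(z)$ within $\epsilon$. By equicontinuity, $z\mapsto v_z$ may be taken piecewise constant. Set
$$\bar v=\int v_z(\cdot+z)\psi_R(z)\,dz,\qquad\bar\zeta=\int\zeta(\cdot+z)\psi_R(z)\,dz.$$
Then $\|\bar v-\bar\zeta\|_\infty\le a$. Since $\psi$ is even and $A$ is $C^2$,
$$\nabla^2\bar v\succeq-\int A(\cdot+z)\psi_R(z)\,dz\succeq-A-CR^2I.$$
Since $\|\zeta\|_\infty\le2a$, differentiating the kernel gives $\|\nabla^2\bar\zeta\|\le Ca/R^2$. Both $R^2$ and $a/R^2$ equal $\sqrt a$, so
$$\frac{\bar v-\bar\zeta}{1+C\sqrt a}\in\mathcal S_A(a).$$
By linearity of $\mathbb W^*$, and letting $\epsilon\to0$,
$$\int F_\zeta(z)\psi_R(z)\,dz\le(1+C\sqrt a)\,\mathscr D_A(a)+\mathbb W^*(\bar\zeta).$$

The function $\bar\zeta$ is nonrandom, so $\mathbb E\mathbb W^*(\bar\zeta)=0$. Taking expectations gives $\mathbb EF_\zeta(0)\le(1+C\sqrt a)D_A(a)$. With (5.8) and (5.9),
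$$D_A(2a)-D_A(a)\le C\big(h^4\sqrt a+n^{-1/2}a^{1-d/4}\big).$$
Sum over $a=2^ka_1<a_0$, $k\ge0$. Both series are geometric, and the second is decreasing because $d>4$. As $D_A$ is nondecreasing,
$$D_A(a_0)-D_A(a_1)\le C\big(h^4\sqrt{a_0}+n^{-1/2}a_1^{1-d/4}\big).\tag{5.10}$$

**General design and variance.** Let $\Psi$ be the Rosenblatt transformation of $f/Z$. Its $j$th component is the conditional distribution function of the $j$th coordinate given the preceding ones. It is a $C^3$ diffeomorphism of $\mathbb T$, and $\Psi(x_j^*)$ is uniform.

Put $\Phi=\Psi^{-1}$ and $Tv=(\sigma v)\circ\Phi$. Then
$$\mathbb W^*(v)=\frac1n\sum_{j\le\lceil Zn\rceil}e_j^*\,(Tv)(\Psi(x_j^*)).$$
Let $A=(\sigma\circ\Phi)\,J'(H\circ\Phi)J$, where $J$ is the Jacobian matrix of $\Phi$. This field is $C^2$ and positive definite.

For $v\in\mathcal S(a)$, we have $|v|+\|\nabla v\|\le C\sqrt a$. The product and chain rules, justified by mollifying $v$, give $\nabla^2(Tv)\succeq-A-C\sqrt a\,I$. The same calculation applies to $T^{-1}$. Thus, for a constant $C_2\ge1$,
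$$T\mathcal S(a)\subset(1+C\sqrt a)\,\mathcal S_A(C_2a),\qquad T^{-1}\mathcal S_A(a/C_2)\subset(1+C\sqrt a)\,\mathcal S(a).$$
Together with (5.8), these inclusions imply
$$\mathbb E[\mathscr D(a_0)-\mathscr D(a_1)]\le D_A(C_2a_0)-D_A(a_1/C_2)+Ch^4\sqrt{a_0}.$$
Now apply (5.10). ∎

### 5.5 Proof of Theorem 4.1

The lower bound follows from Theorem 3.1. For the upper bound, let $u=\widehat\mu-\mu$, and take $w$ from Lemma 3.1. Put
$$a_0=C_1h^2,\qquad a_1=n^{-2/(d+4)}\le h^2,$$
and let $v\in\mathcal S(a_1)$ attain $\mathscr D(a_1)$.

Since $\mu+v\in\mathcal F$, comparing residual sums of squares gives
$$\tfrac12\|u\|_n^2\le\tfrac12a_1^2+\mathbb W(u-v).$$
By Lemma 3.1(iii),
$$\tfrac14\|u\|_n^2\le\tfrac12a_1^2+C_1h^5+\mathbb W\big((1-w)u-v\big).\tag{5.11}$$

Let $w_0$ be the weight that Lemma 5.3 assigns to the boundary cells of §5.2 alone. Then $\int w_0\le Ch$. The function $v$ is tame on every cell. Define
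$$g=(1-w)u\,1_{\mathcal X}+(1-w_0)v\,1_{\mathbb T\setminus\mathcal X}.$$
This function vanishes near $\partial\mathcal X$. It satisfies $\nabla^2g\succeq-H$ inside $\mathcal X$ by Lemma 3.1(ii), and outside $\mathcal X$ by Lemma 5.3(b). Hence $g\in\mathcal S(a_0)$. Moreover,
$$\big((1-w)u-v\big)1_{\mathcal X}=g-v+w_0v\,1_{\mathbb T\setminus\mathcal X}.$$
Summing Lemma 5.3(c) over the cells gives $|\mathbb W^*(w_0v1_{\mathbb T\setminus\mathcal X})|\le Ch^5$. By (4.1),
$$\mathbb W\big((1-w)u-v\big)\le\mathscr D(a_0)-\mathscr D(a_1)+Ch^5+2a_0S.\tag{5.12}$$

Inequalities (5.11) and (5.12) hold with overwhelming probability, and the right side of (5.12) is always nonnegative. Since $\mu\in\mathcal F$, we always have $\|u\|_n^2\le4n^{-1}\sum_i\varepsilon_i^2$. By Cauchy–Schwarz, the exceptional event contributes $o(h^5)$ to $\mathbb E\|u\|_n^2$.

Lemma 4.1 and (4.1) now give
$$\mathbb E\|u\|_n^2\lesssim a_1^2+h^5+h^4\sqrt{a_0}+n^{-1/2}a_1^{1-d/4}+a_0n^{-1/2}.$$
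The first and fourth terms both equal $n^{-4/(d+4)}$. The others are $O(h^5)$. ∎

### 5.6 Proof of Theorem 4.2

Write $\|g\|_f^2=\int_{\mathcal X}g^2f$. Gao and Wellner [9] proved that the uniformly bounded convex functions on a polytope can be covered by $\exp(C\epsilon^{-d/2})$ brackets of $L_2$ width $\epsilon$. Since $f$ is bounded, the same holds for $\|\cdot\|_f$. We may take the endpoints of each bracket $[\ell,\ell']$ to be uniformly bounded.

For each function $g=\ell-\mu$ or $g=\ell'-\ell$, Bernstein's inequality gives
$$\mathbb P\Big(\big|\|g\|_n^2-\|g\|_f^2\big|>\tfrac12\|g\|_f^2+\epsilon^2\Big)\le2\exp(-cn\epsilon^2).$$
Take $\epsilon^2$ to be a sufficiently large multiple of $n^{-4/(d+4)}$. A union bound and the triangle inequality show that, with overwhelming probability,
$$\|\widehat\mu-\mu\|_f^2\le C\big(\|\widehat\mu-\mu\|_n^2+\epsilon^2\big),\qquad\|\widehat\mu-\mu\|_n^2\le C\big(\|\widehat\mu-\mu\|_f^2+\epsilon^2\big).$$
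Both losses are bounded, so the exceptional event is negligible. The upper bounds follow from Theorem 4.1. So does the lower bound for $d\ge7$, because then $\epsilon^2=o(h^5)$. ∎

## 6. Conclusion

At smooth regression functions with positive definite Hessian on a polytope, convex least squares attains the minimax rate in dimensions five and six, although its worst-case risk there is suboptimal. From dimension seven on, it is suboptimal at every such function, with exact rate $n^{-5/(2d)}$. A boundary layer of width $n^{-1/(2d)}$ accounts for a fixed fraction of that risk. The exact order in dimensions five and six, and the leading constant in higher dimensions, remain open.
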